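\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[a4paper,width=16.5cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\ovl}{\overline}

\title[Galois orbits of periodic points]{Galois orbits of periodic points for cohomologically hyperbolic maps}
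\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a polarized endomorphism of degree $d$ of a projective variety over a number field $K$. We show that the points of period $n$ generate an extension of $K$ of degree at least $cd^n/n$, where the base $d$ is optimal. We also remove the polarization. We obtain explicit exponential lower bounds for this degree, and for the Galois orbits of most periodic points, for all rational maps with dominant topological degree, all birational surface maps with exponential degree growth, and all H\'enon-type automorphisms. These follow from a counting theorem valid for every cohomologically hyperbolic rational map.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field, $X$ a geometrically integral projective variety over $K$ of dimension $k\geq1$, and $f:X\dashrightarrow X$ a dominant rational map over $K$. When $X$ is smooth and $f$ is a polarized endomorphism, Dinh and Yap \cite[Theorem 1.1]{DY25} found an unspecified $\lambda>1$ such that, for large $n$, all but a proportion $\lambda^{-n}$ of the points of period $n$ have at least $\lambda^n$ conjugates. In particular these points generate a field of degree at least $\lambda^n$. In this paper we find the best exponential rate for that degree, and we prove both statements for a much larger class of maps.

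We write $\Per_n$ for the set of points $x\in X(\ovl K)$ such that $f$ is defined at $x,f(x),\ldots,f^{n-1}(x)$ and $x$ is an isolated solution of $f^n(x)=x$. For a polarized endomorphism this is the set of all fixed points of $f^n$. Cardinalities are taken without multiplicity, and $\mult_n(x)$ denotes the length at $x$ of the fixed point scheme of $f^n$.

Fix a very ample divisor $H$ on $X$. For $0\leq q\leq k$, put
$$\deg_q(f^n)=\big((f^n)^*H\big)^q\cdot H^{k-q},\qquad d_q=\lim_{n\to\infty}\deg_q(f^n)^{1/n},$$
the intersection number being computed on the graph of $f^n$. The dynamical degrees $d_q\geq 1$ exist, are birational invariants, and form a log-concave sequence with $d_0=1$ \cite{DS05,Dan20}. The map $f$ is \emph{cohomologically hyperbolic} if one of them, say $d_p$, is larger than all the others. We then define $\rho>1$ by
\begin{equation}\label{e:rho}
\frac1{\log\rho}=\frac1{\log(d_p/d_{p-1})}+\frac1{\log(d_p/d_{p+1})},
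\end{equation}
where the last term is omitted if $p=k$. A polarized endomorphism of degree $d\geq2$ has $d_q=d^q$ and $\rho=d$.

\begin{theorem}\label{t:main}
Assume one of the following.
\begin{enumerate}
\item[(a)] $f$ has dominant topological degree, that is, $d_k>d_{k-1}$. Here $\rho=d_k/d_{k-1}$.
\item[(b)] $f$ is a birational map of a surface with $d_1>1$. Here $\rho=d_1^{1/2}$.
\item[(c)] $f$ is a H\'enon-type (regular) polynomial automorphism of $\A^k$. Here $\rho=d_p^{1/k}$.
\item[(d)] More generally, $f$ is cohomologically hyperbolic and $|\Per_n|^{1/n}\to d_p$.
\end{enumerate}
Then for every $1<\lambda<\rho$ and all large $n$,
$$[K(\Per_n):K]\geq\lambda^n.$$
Moreover, for every $1<\lambda<\rho^{k/(k+1)}$ there is $\eta>1$ such that, for all large $n$, at most $\eta^{-n}|\Per_n|$ points of $\Per_n$ have a Galois orbit of size less than $\lambda^n$.
\end{theorem}

Case (a) contains the theorem of Dinh--Yap. That theorem was preceded by work of Baker \cite{Bak06} on $\P^1$, where every $\lambda<d$ was already obtained for the degree of $K(\Per_n)$, of Masser \cite{Mas84} on abelian varieties, and of Yap \cite{Yap24} on polarized endomorphisms of surfaces. In two cases we can be more precise.

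\begin{theorem}\label{t:sharp}
If $f$ is a polarized endomorphism of degree $d\geq2$, there is $c>0$ such that
$$[K(\Per_n):K]\geq c\,d^n/n\qquad\text{for all }n\geq1.$$
If $f$ is a birational map of a surface with $d_1>1$, the same holds with $d_1^{1/2}$ in place of $d$.
\end{theorem}

Neither base can be increased, see Example \ref{ex:sharp}. Both theorems come from an upper bound for the number of periodic points of small degree. It requires no assumption on the growth of $|\Per_n|$. Put
$$\Theta_n=\min_{0\leq j\leq n}\ \max_{0\leq q<k}\ \deg_{q+1}(f^j)\deg_q(f^{n-j}).$$
We will see that $\Theta_n\leq(d_p/\rho)^ne^{o(n)}$.

\begin{theorem}\label{t:count}
Let $f$ be cohomologically hyperbolic. There is $c>0$ such that for all integers $n,\mu\geq1$, all $D\geq 1$ and all finite extensions $L/K$,
$$\big|\{x\in\Per_n:\ \mult_n(x)\leq\mu,\ [L(x):L]\leq D\}\big|\leq c\,\mu^c\,n\,[L:K]\,D^{1+1/k}\,\Theta_n.$$
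\end{theorem}

The proofs in \cite{Yap24,DY25} rest on quantitative equidistribution for points of small canonical height. We use neither a canonical height nor an equidistribution theorem for small points. Dropping one of the $k$ equations of $\Per_n$ gives a curve through the periodic points, whose image under a suitable iterate $f^j$ has degree $O(\Theta_n)$. The periodic points are well separated on this curve at all places. The arithmetic Hodge index theorem then forces their Galois orbits to have nearly the same averages against test functions, and this is impossible for small orbits.

We leave two questions open. We do not know whether the exponent $k/(k+1)$ for individual orbits can be replaced by $1$, even on $\P^1$. We also do not prove that the growth condition in (d) holds for every cohomologically hyperbolic map, although this is expected; see \cite{Li26} for recent work on counting periodic points.

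\section{Separated zeros on curves}\label{s:curves}

In this section we bound the number of well separated zeros of a rational function that have small Galois orbits. No dynamics is involved.

Let $L\subset\ovl L\subset\C$ be a number field, $Y$ a smooth projective geometrically integral curve over $L$, and $t\in L(Y)$ a non-constant function. Let $S$ be a finite set on which $\Gal(\ovl L/L)$ acts. Let $(\Sigma_x)_{x\in S}$ be pairwise disjoint non-empty sets of zeros of $t$ with $\sigma(\Sigma_x)=\Sigma_{\sigma x}$ for all $\sigma$. Put
$$Z_x=\sum_{y\in\Sigma_x}\ord_y(t)[y],\qquad m_x=\deg Z_x.$$

Fix a finite Galois extension $L'/L$ over which all zeros of $t$ are rational. For a place $w$ of $L'$, let $|\cdot|_w$ extend a standard absolute value of $\Q$, and put $n_w=[L'_w:\Q_w]/[L':\Q]$. Let $Y_w$ be the associated Riemann surface, or Berkovich curve over $\C_w$. Let $r_{x,w}$ be the largest $r\in(0,1]$ such that no connected component of $\{|t|_w<r\}\subset Y_w$ contains both a point of $\Sigma_x$ and a zero of $t$ outside $\Sigma_x$. The maximum is attained because the components are path-connected. We measure the separation of $\Sigma_x$ by
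$$A_x=\sum_wn_w\log(1/r_{x,w}).$$

\begin{proposition}\label{p:curve}
Assume that $m_x\leq\mu$ and $A_x\leq A$ for all $x\in S$, and that every Galois orbit in $S$ has at most $D$ elements. Let $\psi:Y\to\P^{R-1}$ be a morphism over $L$ which is constant on each $\Sigma_x$ and whose image lies in no hyperplane. Put $\ell=\deg\psi^*\mathcal O(1)$. If $R\geq4D$, then
$$|S|\leq c_0\big([L:\Q]A+\mu^2\big)D\,\ell,$$
where $c_0$ is an absolute constant.
\end{proposition}

The proof combines two known ideas. Applying the Hodge index theorem to Green functions supported near algebraic points goes back to Bost \cite{Bos99} and Bost--Chambert-Loir \cite{BCL09}; compare also the regularized energies of \cite{FRL06}. Using a balanced map to projective space as a test function is the method of Bourguignon--Li--Yau \cite{BLY94} for bounding the first eigenvalue of the Laplacian.

Let $B_{x,w}$ be the union of the components of $\{|t|_w<r_{x,w}\}$ that meet $\Sigma_x$. Since $t$ is proper and open, every component of a set $\{|t|_w<r\}$ contains a zero of $t$. Two such components, possibly for different $r$, are nested or disjoint. Hence for fixed $w$ the sets $B_{x,w}$ are pairwise disjoint.

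Let $w_0$ be the place given by $L'\subset\C$, and abbreviate $r_x=r_{x,w_0}$, $B_x=B_{x,w_0}$. Given radii $s_x\in[r_x/2,r_x)$, let $\nu_x$ be the pull-back by $t|_{B_x}$ of the uniform probability measure on the circle of radius $s_x$. It has mass $m_x$. For a smooth function $\varphi$ on $Y(\C)$, put
$$\varphi^\sharp(x)=\frac1{m_x}\int\varphi\,d\nu_x,\qquad \Dir(\varphi)=\frac1{2\pi}\int_{Y(\C)}|\nabla\varphi|^2.$$
Let $\Av$ be the operator that averages a function on $S$ over each Galois orbit.

\begin{lemma}\label{l:energy}
If $A_x\leq A$ for all $x$, then for every smooth $\varphi:Y(\C)\to\R$ there is $b\in\R$ with
$$\sum_{x\in S}|\Av\varphi^\sharp(x)-b|^2\leq\big([L:\Q]A+1\big)\Dir(\varphi).$$
\end{lemma}

\begin{proof}
We use potential theory on $Y_w$, for which we refer to \cite{Thu05} at finite places. Normalize the Laplacian by $\Delta\log|h|_w=\dv(h)$. A divisor $Z$ of degree $0$ over $L'$ has a potential $g_{Z,w}$, unique up to a constant, with $\Delta g_{Z,w}=-Z$. If $Z,Z'$ are two such divisors with disjoint supports, then $g_{Z',w}(Z)$ is N\'eron's local symbol. It vanishes for almost all $w$, and
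\begin{equation}\label{e:neron}
\sum_wn_w\,g_{Z',w}(Z)=-\langle Z,Z'\rangle,
\end{equation}
where $\langle\cdot,\cdot\rangle$ is the positive semi-definite N\'eron--Tate pairing on the Jacobian. This is the form of the arithmetic Hodge index theorem that we need, see \cite{Gro86,Zha93}.

Let $a\in\R^S$ satisfy $\sum m_xa_x=0$. Put $Z=\sum a_xZ_x$, and define $g_{Z,w}$ by linearity. The function $h_{x,w}=g_{Z,w}+a_x\log|t|_w$ extends harmonically to $B_{x,w}$. Consider the quadratic form
$$\En_w(a)=\sum_xa_x\,h_{x,w}(Z_x).$$
If $a$ is integral, choose $h\in L'(Y)$ such that $h/t^{a_x}$ takes the value $1$ at every point of $\Sigma_x$, for all $x$. Then $Z'=Z-\dv(h)$ has support disjoint from the $\Sigma_x$, and its potential is $g_{Z,w}+\log|h|_w$. So $\En_w(a)=g_{Z',w}(Z)$. Since $Z'$ is linearly equivalent to $Z$, formula \eqref{e:neron} gives
\begin{equation}\label{e:global}
\sum_wn_w\En_w(a)\leq0.
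\end{equation}
Almost all the forms $\En_w$ vanish, so \eqref{e:global} extends to real $a$ by homogeneity and density.

Now fix $w$ and radii $0<s_{x,w}<r_{x,w}$. Let $g$ be equal to $h_{x,w}-a_x\log\max(|t|_w,s_{x,w})$ on $B_{x,w}$, and to $g_{Z,w}$ outside these sets. This is a bounded continuous function, and
$$\Delta g=-\sum_xa_x\nu_{x,w},\qquad\text{where }\ \nu_{x,w}=\Delta\log\max(|t|_w,s_{x,w})\big|_{B_{x,w}}.$$
On $B_{x,w}$, the function $\log^+(s_{x,w}/|t|_w)$ has compact support and Laplacian $\nu_{x,w}-Z_x$. By Green's formula, $\nu_{x,w}$ has mass $m_x$ and $\int h_{x,w}\,d\nu_{x,w}=h_{x,w}(Z_x)$. Therefore
\begin{equation}\label{e:local}
-\int g\,\Delta g=\En_w(a)+\sum_xm_xa_x^2\log(1/s_{x,w}).
\end{equation}
The left side is non-negative. At an archimedean place it is the Dirichlet integral of $g$, and at a finite place it is the integral of the squared slope of $g$ over a finite graph. Letting $s_{x,w}\to r_{x,w}$, we get
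$$Q_w(a):=\En_w(a)+\sum_xm_xa_x^2\log(1/r_{x,w})\geq0.$$
By \eqref{e:global}, we also have $\sum_wn_wQ_w(a)\leq A\sum m_xa_x^2$.

Suppose that $a$ is Galois invariant. Then $Q_w(a)=Q_{w_0}(a)$ for all places $w$ conjugate to $w_0$ over $L$, and these have total weight at least $1/[L:\Q]$. Hence $Q_{w_0}(a)\leq[L:\Q]A\sum m_xa_x^2$. Use \eqref{e:local} at $w_0$ with the radii $s_x\geq r_x/2$. The Cauchy--Schwarz inequality for the Dirichlet form gives
$$\Big(\sum_xm_xa_x\varphi^\sharp(x)\Big)^2=\Big(\int\varphi\,\Delta g\Big)^2\leq\big([L:\Q]A+\log2\big)\Dir(\varphi)\sum_xm_xa_x^2.$$
Take $a=\Av\varphi^\sharp-b$, with $b$ chosen so that $\sum m_xa_x=0$. As $m_x$ and $a_x$ are Galois invariant, the left side equals $(\sum m_xa_x^2)^2$. The lemma follows because $m_x\geq1$.
\end{proof}

For $z\in\P^{R-1}(\C)$, let $\Pi(z)$ be the orthogonal projector of $\C^R$ onto the line $z$. We give Hermitian matrices the Hilbert--Schmidt norm, and $\P^{R-1}(\C)$ the metric induced by $\Pi$. This is the Fubini--Study metric for which lines have area $2\pi$. The next lemma is an area--diameter estimate like the one in \cite{BD01}. We need its constant to be independent of $R$.

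\begin{lemma}\label{l:diam}
Let $\psi:Y(\C)\to\P^{R-1}(\C)$ be a non-constant holomorphic map which is constant on $\Sigma_x$. Let $\alpha_x$ be the area of $\psi(B_x)$, counted with multiplicity. Then there is $s_x\in[r_x/2,r_x)$ such that $\psi(B_x\cap\{|t|\leq s_x\})$ has diameter $O(m_x\sqrt{\alpha_x})$, with an absolute implied constant.
\end{lemma}

\begin{proof}
Let $l(s)$ be the length of the image of $B_x\cap\{|t|=s\}$. Cauchy--Schwarz in polar coordinates gives $\int_{r_x/2}^{r_x}l(s)^2\,ds/s\leq2\pi m_x\alpha_x$. So we may choose $s_x$, not the modulus of a critical value of $t$, with $l(s_x)=O(\sqrt{m_x\alpha_x})$. The boundary of $B'=B_x\cap\{|t|<s_x\}$ consists of at most $m_x$ closed curves.

Let $y\in B'$, and let $\delta$ be the distance from $\psi(y)$ to $\psi(\partial B')$. Over the ball of radius $\delta$ about $\psi(y)$, the map $\psi|_{B'}$ is proper, so its image is an analytic curve through the center. On the unit ball of the affine chart centered at $\psi(y)$, our metric is comparable to the Euclidean one with absolute constants. Lelong's inequality therefore gives $\delta=O(\sqrt{\alpha_x})$.

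Thus $\psi(\ovl{B'})$ is covered by the $O(\sqrt{\alpha_x})$-neighbourhoods of at most $m_x$ curves of total length $l(s_x)$. It is connected, because each component of $B'$ meets $\Sigma_x$. The bound on the diameter follows.
\end{proof}

The last ingredient is an approximate balancing statement, of the kind found in \cite{Bar98}.

\begin{lemma}\label{l:balance}
Let $(z_x)_{x\in S}$ be points of $\P^{R-1}(\C)$. Call a subset of $S$ a basis if it has $R$ elements and the corresponding points span. Let $\omega$ be a convex combination of uniform probability measures on bases. Then there is $T\in\mathrm{GL}_R(\C)$ with $\|\sum_x\omega(x)\Pi(Tz_x)\|^2\leq2/R$.
\end{lemma}

\begin{proof}
Choose vectors $e_x$ representing $z_x$. By Hadamard's inequality, the function
$$J(T)=\sum_x\omega(x)\log\|Te_x\|^2-\frac1R\log|\det T|^2$$
is bounded below. Choose $T$ with $J(T)\leq\inf J+1/(4R)$. The matrix $P=R\sum\omega(x)\Pi(Tz_x)$ is positive definite with trace $R$. By concavity of the logarithm,
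$$-\frac1{4R}\leq J(P^{-1/2}T)-J(T)=\sum_x\omega(x)\log\operatorname{tr}\big(P^{-1}\Pi(Tz_x)\big)+\frac{\log\det P}R\leq\frac{\log\det P}R.$$
So the eigenvalues $\beta_i$ of $P$ satisfy $\sum(\beta_i-1-\log\beta_i)\leq1/4<1-\log2$. They are therefore at most $2$, and $\|P/R\|^2\leq2/R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:curve}]
We may assume $|S|\geq2\ell$. Put $z_x=\psi(\Sigma_x)$. A hyperplane contains $z_x$ for at most $\ell$ indices $x$. So a maximal family of disjoint bases covers at least half of $S$. Let $\omega$ be the Galois average of the uniform probability measure on their union. Then $\omega$ is Galois invariant and $\omega(x)\leq2/|S|$. Conjugates of bases are bases, so Lemma \ref{l:balance} provides a matrix $T$. Put $\Phi=\Pi\circ T\circ\psi$, and write $\Phi(x)$ for its value on $\Sigma_x$.

The matrix $\Av\Phi(x)$ has trace $1$ and rank at most $D$, so $\|\Av\Phi(x)\|^2\geq1/D$. Hence, for every Hermitian matrix $b$,
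\begin{equation}\label{e:lower}
\begin{split}
\frac2{|S|}\sum_x\|\Av\Phi(x)-b\|^2&\geq\sum_x\omega(x)\|\Av\Phi(x)\|^2-\Big\|\sum_x\omega(x)\Phi(x)\Big\|^2\\
&\geq\frac1D-\frac2R\geq\frac1{2D}.
\end{split}
\end{equation}

The holomorphic map $T\circ\psi$ has area $2\pi\ell$. Choose the radii $s_x$ by applying Lemma \ref{l:diam} to it. Since the $B_x$ are disjoint, $\sum_x\|\Phi^\sharp(x)-\Phi(x)\|^2=O(\mu^2\ell)$, and applying $\Av$ does not increase this sum. As $\Phi$ is conformal, its coordinates $\Phi_i$ in an orthonormal basis satisfy $\sum_i\Dir(\Phi_i)=2\ell$. Lemma \ref{l:energy}, applied to each $\Phi_i$, thus gives a matrix $b$ with
$$\sum_x\|\Av\Phi(x)-b\|^2=O\big(([L:\Q]A+\mu^2)\ell\big).$$
Comparing with \eqref{e:lower} proves the proposition.
\end{proof}

\section{Upper bounds for degrees and for heights}\label{s:degrees}

From now on $f$ is cohomologically hyperbolic and $X\subset\P^M$ is embedded by $H$. Constants implied by $\ll$ and $O(\cdot)$ depend only on $K,X,H,f$. Everything before Proposition \ref{p:height} is geometric and holds equally for maps defined over $\C$. We begin with a standard form of B\'ezout's inequality.

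\begin{lemma}\label{l:bezout}
Let $N,N'$ be nef Cartier divisors on an integral projective variety $W$ of dimension $e$. Let $B$ be the common zero scheme of some sections of $N$. The sum of the $N'$-degrees of the $i$-dimensional irreducible components of $B$ is at most $N'^i\cdot N^{e-i}$. The sum of the lengths of $B$ at its isolated points in the smooth locus of $W$ is at most $N^e$.
\end{lemma}

\begin{proof}
Start with the cycle $W$ and repeat the following step $e-i$ times: discard the components contained in $B$, and intersect the rest with a general linear combination of the sections. By nefness, the resulting effective $i$-cycle has $N'$-degree at most $N'^i\cdot N^{e-i}$. The discarded varieties have dimension greater than $i$, so none contains an $i$-dimensional component of $B$. All these components therefore occur in the cycle. For $i=0$, the coefficient of a smooth isolated point is the colength of the ideal generated by the $e$ chosen sections, which is at least the length of $B$.
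\end{proof}

Let $X_n$ be the open set of points $x$ such that $f$ is defined at $x,\ldots,f^{n-1}(x)$. For $0\leq j\leq n$, let $\Gamma_{j,n}\subset X^3$ be the closure of $\{(x,f^j(x),f^n(x)):x\in X_n\}$. We view $X_n$ as an open subset of $\Gamma_{j,n}$. Let $H_0,H_1,H_2$ be the pull-backs of $H$ by the three projections. Intersection numbers of these classes are among the mixed degrees studied by Xie \cite{Xie24}.

\begin{lemma}\label{l:mixed}
On $\Gamma_{j,n}$ we have
$$H_1\cdot(H_0+H_2)^{k-1}\ll\max_{0\leq q<k}\deg_{q+1}(f^j)\deg_q(f^{n-j}).$$
Moreover $\Theta_n\leq(d_p/\rho)^ne^{o(n)}$.
\end{lemma}

\begin{proof}
The first assertion is clear for $k=1$, so let $k\geq2$. The reverse Khovanskii--Teissier inequality \cite{LX17,JL23} states that nef divisors $N_0,N_1,N_2$ on a projective variety of dimension $e$ satisfy
$$(N_1^e)(N_2^q\cdot N_0^{e-q})\leq\binom eq(N_2^q\cdot N_1^{e-q})(N_1^q\cdot N_0^{e-q}).$$
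Apply it on the pull-back of a general hyperplane by the middle projection, which is integral by Bertini's theorem. We obtain
$$(H_1^k)(H_1\cdot H_2^q\cdot H_0^{k-1-q})\leq\binom{k-1}q(H_2^q\cdot H_1^{k-q})\deg_{q+1}(f^j).$$
By the projection formula, $(H_2^q\cdot H_1^{k-q})/(H_1^k)=\deg_q(f^{n-j})/(H^k)$. Expanding $(H_0+H_2)^{k-1}$ gives the first assertion.

For the second, take $j=0$ if $p=k$. Otherwise put $a=\log(d_p/d_{p-1})$ and $b=\log(d_p/d_{p+1})$. By log-concavity, $d_{q+1}^jd_q^{n-j}$ is at most $d_p^ne^{-a(n-j)}$ for $q<p$, and at most $d_p^ne^{-bj}$ for $q\geq p$. Take $j=\lfloor na/(a+b)\rfloor$, and note that $\log\rho=ab/(a+b)$ by \eqref{e:rho}.
\end{proof}

Part (a) below extends the bound of \cite[Proposition 3.1]{DY25} for periodic points on a hypersurface.

\begin{proposition}\label{p:bezout}
\begin{enumerate}
\item[(a)] A hypersurface of $\P^M$ of degree $m$ that does not contain $X$ contains $O(m\Theta_n)$ points of $\Per_n$.
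\item[(b)] If $U\subset X$ is a dense open set, then at most $O_U(n\Theta_n)$ points of $\Per_n$ have an orbit not contained in $U$.
\item[(c)] The sum of $\mult_n(x)$ over the points of $\Per_n$ in the smooth locus of $X$ is at most $d_p^ne^{o(n)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The map $f$ is an automorphism of the fixed locus of $f^n$ in $X_n$, with inverse $f^{n-1}$. So it permutes $\Per_n$. The equations of the diagonal of $\P^M\times\P^M$ give sections of $H_0+H_2$ on $\Gamma_{j,n}$, which cut out the fixed point scheme on $X_n$. Since $(H_0+H_2)^k=\sum_q\binom kq\deg_q(f^n)$, Lemma \ref{l:bezout} gives (c).

Let $Z$ be a hypersurface as in (a), and let $j$ attain the minimum defining $\Theta_n$. The pull-back of $Z$ by the middle projection is an effective divisor of class $mH_1$. Apply Lemma \ref{l:bezout} to its components. At most $mH_1\cdot(H_0+H_2)^{k-1}\ll m\Theta_n$ points $x\in\Per_n$ satisfy $f^j(x)\in Z$. As $f^j$ permutes $\Per_n$, this proves (a). For (b), apply (a) to a hypersurface containing $X\setminus U$.
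\end{proof}

Let $h$ be the absolute logarithmic Weil height on $\P^M$. The next argument is the bigness argument of Xie \cite{Xie24}. Heights of periodic points of rational maps are studied further by Matsuzawa--Sano \cite{MS26}.

\begin{proposition}\label{p:height}
There is a dense open set $U\subset X$, defined over $K$, such that every $x\in\Per_n$ with orbit in $U$ satisfies $\sum_{l=0}^{n-1}h(f^l(x))\ll n$.
\end{proposition}

\begin{proof}
On $\Gamma_{i,2i}$, put $N=H_0+H_2$. Then $N^k\geq\deg_p(f^{2i})$. Since $d_qd_{q+1}<d_p^2$ for all $q$, Lemma \ref{l:mixed} shows that $N^k>3k\,N^{k-1}\cdot H_1$ for some fixed large $i$. By Siu's criterion \cite[Theorem 2.2.15]{Laz04}, the divisor $N-3H_1$ is big. A multiple of it is effective, so
$$3h(f^i(y))\leq h(y)+h(f^{2i}(y))+O(1)$$
for all algebraic points $y$ of a dense open set $U\subset X_{2i}$. Sum this inequality over $y=x,f(x),\ldots,f^{n-1}(x)$.
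\end{proof}

\section{Proofs of main theorems}

We work in an affine chart $\A^M$ that meets $X$, with coordinates $y_1,\ldots,y_M$, and put $y_0=1$. The map $f$ is the restriction of a rational self-map $F=(F_1/F_0,\ldots,F_M/F_0)$ of $\A^M$, with $F_b\in K[y_1,\ldots,y_M]$. Shrink the open set $U$ of Proposition \ref{p:height} so that it is smooth and contained in $\A^M\setminus\{F_0=0\}$. Let $U_n$ be the open set of points $y$ with $y,\ldots,f^{n-1}(y)\in U$, and put $P_n=\Per_n\cap U_n$.

Let $G_1,\ldots,G_M$ be the coordinates of $F^n(y)-y$. For a family of scalars $u=(u_{iab})$, consider the rational functions
$$E_i=\sum_{a=0}^M\sum_{b=1}^Mu_{iab}\,y_aG_b\qquad(1\leq i\leq k).$$
They are regular on $U_n$, and they come from sections of $2H_0+H_2$ on $\Gamma_{j,n}$.

\begin{proposition}\label{p:construct}
Assume $P_n\neq\emptyset$. There are integers $u_{iab}$ of size $e^{O(n)}$ with the following properties.
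\begin{enumerate}
\item[(a)] At each $x\in P_n$, the functions $E_1,\ldots,E_k$ generate an ideal of $\mathcal O_{X,x}$ of colength $\mult_n(x)$.
\item[(b)] The set $\{E_1=\cdots=E_{k-1}=0\}\subset U_n$ has an irreducible component $Y_0$ which is a geometrically integral curve over $K$ and contains $P_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
A non-zero complex polynomial of degree $\delta$ is non-zero at some point with coordinates in $\{0,\ldots,\delta\}$. So it suffices to show that each property holds for all integral $u$ outside a hypersurface of degree $e^{O(n)}$.

(a) The ideal $I_x=(G_1,\ldots,G_M)$ of $\mathcal O_{X,x}$ has colength $\mult_n(x)$. It is the pull-back of the ideal of the diagonal at a smooth point, so it has $k$ generators, and it cannot have fewer. Thus $I_x/\mathfrak m_xI_x$ has dimension $k$, and it is spanned by the $y_aG_b$. By Nakayama's lemma, the $E_i$ generate $I_x$ unless $u$ is a zero of a certain non-zero determinant of degree $k$. Take the product of these determinants over $P_n$, which has $e^{O(n)}$ elements by Proposition \ref{p:bezout}(c).

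(b) This is clear for $k=1$, so let $k\geq2$. On $\Omega=U_n\setminus\{G_1=\cdots=G_M=0\}$, the functions $y_aG_b$ define a locally closed embedding into projective space, namely the graph of $[G_1:\cdots:G_M]$ followed by the Segre map. Let $V$ be the closure of the image. It is integral of dimension $k$. By Lemma \ref{l:bezout}, its degree $\delta$ is at most $(2H_0+H_2)^k=e^{O(n)}$.

View $u_i=(u_{iab})_{a,b}$ as a linear form on this projective space. Let $\mathrm{Ch}(u_1,\ldots,u_{k-1},v,v')$ be the Chow form of $V$, which has degree $\delta$ in each of its $k+1$ arguments. As a polynomial in $(v,v')$, it is the Chow form of the cycle cut on $V$ by $u_1,\ldots,u_{k-1}$, or zero if that intersection is improper. By Bertini's theorem it is irreducible for general $u$, and so is its restriction to a general projective plane in the variables $(v,v')$. Fix such a plane.

By Ruppert's theorem \cite{Rup86}, the complex ternary forms of degree $e\geq2$ that are reducible or zero are the common zeros of a family of polynomials of degree at most $e^2-1$ in the coefficients. Take $e=2\delta$. Outside a hypersurface of degree at most $4k\delta^3$ in $u$, the restricted form is irreducible. Then $\mathrm{Ch}(u_1,\ldots,u_{k-1},\cdot,\cdot)$ is irreducible too, and $u_1,\ldots,u_{k-1}$ cut a geometrically irreducible curve on $V$.

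For such $u$, the set $\Omega\cap\{E_1=\cdots=E_{k-1}=0\}$ is open in that curve. Let $Y_0$ be its closure in $U_n$, with the reduced structure. At a point $x\in P_n$, the set $\{E_1=\cdots=E_{k-1}=0\}$ has dimension at least $1$, while $x$ is isolated in $U_n\setminus\Omega$. So $x\in Y_0$, and in particular $Y_0$ is not empty.
\end{proof}

Fix such a $u$. Let $Y$ be the smooth projective model of $Y_0$, and let $t=E_k|_Y$. For $x\in P_n$, let $\Sigma_x$ be the set of points of $Y$ above $x$. By (a), the function $t$ vanishes on $\Sigma_x$ but not identically. In the notation of Section \ref{s:curves},
\begin{equation}\label{e:mx}
m_x=\operatorname{length}\mathcal O_{Y_0,x}/(t)\leq\mult_n(x).
\end{equation}

\begin{proposition}\label{p:separation}
If $x\in P_n$ and $\mult_n(x)\leq\mu$, then $A_x\ll\mu^{M+2}n$.
\end{proposition}

\begin{proof}
Call a family of real numbers $\Lambda_w\geq1$, indexed by the places of $L'$, a \emph{gauge}, and call $\sum n_w\log\Lambda_w$ its \emph{height}. We use the maximum norm on $\A^M$. At a finite place, the estimates below hold for points with coordinates in any complete extension of $\C_w$, and hence at Berkovich points.

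\emph{Step 1: bounds for the equations.} There are an integer $e$ and constants $c_w\geq1$ with the following property. If $F_0(z)\neq0$ and
$$\kappa_w(z)=c_w\max\big(1,\|z\|_w,|F_0(z)|_w^{-1}\big)^e,$$
then for $\|\xi\|_w<1/\kappa_w(z)$ we have $F_0(z+\xi)\neq0$ and $\|F(z+\xi)-F(z)\|_w\leq\kappa_w(z)\|\xi\|_w$. This follows by expanding the polynomials $F_b$ at $z$. The constant $c_w$ depends only on the place of $K$ below $w$, and equals $1$ for almost all of these places.

Put $\kappa_w=\prod_{l<n}\kappa_w(f^l(x))$. The gauge $(\kappa_w(z))_w$ has height $O(h(z)+1)$, so $(\kappa_w)$ has height $O(n)$ by Proposition \ref{p:height}. By induction, $F^n(x+\xi)$ is regular for $\|\xi\|_w<1/\kappa_w$, and there it lies within $\kappa_w\|\xi\|_w$ of $x$.

Let $(g_i)$ be the list consisting of $E_1,\ldots,E_k$ and a fixed set of generators of the ideal of $X\cap\A^M$. We regard them as functions of $\xi=y-x$. They vanish at $\xi=0$. Since $u$ has size $e^{O(n)}$, there is a gauge $\Lambda$ of height $O(n)$ such that all the $g_i$ are regular and bounded by $1$ on $\{\|\xi\|_w<1/\Lambda_w\}$. By Cauchy's estimates, their Taylor coefficients of order $l$ are bounded by $\Lambda_w^l$.

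\emph{Step 2: a \L ojasiewicz inequality.} By Proposition \ref{p:construct}(a), the $g_i$ generate an ideal of colength at most $\mu$ in $L'[[\xi]]$. It therefore contains $(\xi)^\mu$. So there are polynomials $q_{bi}$ of degree less than $\mu$ with
$$\xi_b^\mu\equiv\sum_iq_{bi}g_i\pmod{(\xi)^{\mu+1}}\qquad(1\leq b\leq M).$$
For each $b$, this is a linear system for the coefficients of the $q_{bi}$. It has at most $\tau=(\mu+1)^M$ equations, and its entries are bounded by $\Lambda_w^\mu$. By Cramer's rule and the product formula, it has a solution of height at most $\log\tau!+O(\tau\mu n)\ll\mu^{M+1}n$.

The remainder $\xi_b^\mu-\sum_iq_{bi}g_i$ vanishes to order at least $\mu+1$. Apply the Schwarz lemma to it on the polydisc of radius $1/\Lambda_w$. We obtain a gauge $\Lambda'\geq\Lambda$ of height $O(\mu^{M+1}n)$ such that
$$\|\xi\|_w^\mu\leq\Lambda'_w\max\Big(\max_i|g_i(\xi)|_w,\ \|\xi\|_w^{\mu+1}\Big)\qquad\text{for }\|\xi\|_w<1/\Lambda_w.$$
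If $0<\|\xi\|_w<1/\Lambda'_w$, the maximum cannot be attained by the second term.

\emph{Step 3: restriction to the curve.} On $Y$ all the $g_i$ vanish, except $E_k=t$. Viewing $\|\xi\|_w$ as a continuous function $Y_w\to[0,\infty]$, we get
$$|t|_w\geq\|\xi\|_w^\mu/\Lambda'_w\qquad\text{wherever }\|\xi\|_w<1/\Lambda'_w.$$
Let $0<s<1/\Lambda'_w$. The set $\{|t|_w<s^\mu/\Lambda'_w\}$ does not meet $\{\|\xi\|_w=s\}$. So its components through $\Sigma_x$ lie in $\{\|\xi\|_w<s\}$, where the only zeros of $t$ are the points of $\Sigma_x$. Letting $s\to1/\Lambda'_w$ gives $r_{x,w}\geq(\Lambda'_w)^{-\mu-1}$. Summing over $w$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:count}]
By Proposition \ref{p:bezout}(b), we have $|\Per_n\setminus P_n|\ll n\Theta_n$. So it suffices to bound the set $S$ of points $x\in P_n$ with $\mult_n(x)\leq\mu$ and $[L(x):L]\leq D$. This set is stable under $\Gal(\ovl K/L)$, and we may assume it is not empty. Let $Y$, $t$ and $\Sigma_x$ be as above.

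Choose $j$ attaining the minimum defining $\Theta_n$. Let $\pi:Y\to X$ be the morphism induced by $f^j$. It maps $\Sigma_x$ to the single point $f^j(x)$. The closure of $Y_0$ in $\Gamma_{j,n}$ is a component of the zero set of sections of $2H_0+H_2$. So Lemmas \ref{l:bezout} and \ref{l:mixed} give
$$\deg\pi^*H\leq H_1\cdot(2H_0+H_2)^{k-1}\ll\Theta_n.$$

Put $m=\lceil(4\,k!\,D)^{1/k}\rceil$. If $\pi(Y)$ lies in a hypersurface of degree $m$ not containing $X$, then so does $f^j(S)$. In that case $|S|\ll m\Theta_n$ by Proposition \ref{p:bezout}(a), and we are done.

Otherwise, the forms of degree $m$ cut a space of the same dimension $R$ on $\pi(Y)$ as on $X$. In particular $R\geq\binom{m+k}k\geq4D$. They define a morphism $\psi:Y\to\P^{R-1}$ over $K$ with $\ell\ll m\Theta_n$, whose image lies in no hyperplane. By \eqref{e:mx} and Propositions \ref{p:separation} and \ref{p:curve},
$$|S|\ll[L:K]\,\mu^{M+2}\,n\,D\,m\,\Theta_n\ll\mu^{M+2}\,n\,[L:K]\,D^{1+1/k}\,\Theta_n.$$
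This proves the theorem.
\end{proof}

To deduce lower bounds for degrees, we need to know that there are many periodic points. In each of the cases (a), (b), (c) of Theorem \ref{t:main}, the map $f$ is birationally conjugate over $\C$ to a map $f'$ of a projective manifold with the following property: $f'$ has at least $(1-o(1))d_p^n$ repelling or saddle points of period $n$ whose orbits avoid the indeterminacy set.

In case (a), this is the theorem of Dinh--Nguy\^en--Truong \cite[Theorem 1.1]{DNT15}, applied on a resolution of $X$. In case (b), it was proved by Dujardin \cite{Duj06} under the Bedford--Diller energy condition. By Jonsson--Reschke \cite{JR18}, that condition holds on a suitable model for every such map defined over a number field. Case (c) is due to Dinh--Sibony \cite{DS16}.

Repelling and saddle points have multiplicity one. By Proposition \ref{p:bezout}(b) and Lemma \ref{l:mixed}, applied to $f'$, all but $o(d_p^n)$ of them have their orbit in an open set on which the conjugacy is an isomorphism. So in these three cases
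\begin{equation}\label{e:many}
\big|\{x\in\Per_n:\mult_n(x)=1\}\big|\geq(1-o(1))\,d_p^n.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:main}]
In all four cases $|\Per_n|\geq d_p^ne^{-o(n)}$. Let $1<\lambda_0<\rho$, and suppose that $[L:K]D^{1+1/k}\leq\lambda_0^n$. Choose $\eta_0>1$ with $\eta_0^{c+1}\lambda_0<\rho$, where $c$ is the constant of Theorem \ref{t:count}. Put $\mu=\lceil\eta_0^n\rceil$.

Consider the points $x\in\Per_n$ with $[L(x):L]\leq D$. By Theorem \ref{t:count} and Lemma \ref{l:mixed}, at most $(d_p/\eta_0)^ne^{o(n)}$ of them have multiplicity at most $\mu$. The same bound holds for those of larger multiplicity, by Proposition \ref{p:bezout}(c) on the smooth locus and Proposition \ref{p:bezout}(a) on the singular locus. So, for any fixed $1<\eta<\eta_0$ and all large $n$, these points form a proportion at most $\eta^{-n}$ of $\Per_n$. This is uniform in $L$ and $D$.

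For the first assertion take $D=1$ and $\lambda_0=\lambda$. We see that no extension of degree at most $\lambda^n$ makes all of $\Per_n$ rational. For the second take $L=K$, $D=\lambda^n$ and $\lambda_0=\lambda^{1+1/k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
Apply Theorem \ref{t:count} with $\mu=D=1$ and $L=K(\Per_n)$. By \eqref{e:many}, for large $n$,
$$[K(\Per_n):K]\gg\frac{d_p^n}{n\,\Theta_n}.$$
If $f$ is polarized, choose $H$ with $f^*H\sim dH$. Then $\deg_q(f^n)=d^{qn}(H^k)$, and $j=0$ gives $\Theta_n\ll d^{(k-1)n}$. If $f$ is a birational surface map with $d_1>1$, then $\deg_0(f^n)$ and $\deg_2(f^n)$ are constant, and $\deg_1(f^n)\ll d_1^n$ by \cite{DF01}. So $j=\lfloor n/2\rfloor$ gives $\Theta_n\ll d_1^{n/2}$. Decreasing the constant takes care of the small values of $n$.
\end{proof}

\begin{example}\label{ex:sharp}
For the map $[y_0^d:\cdots:y_k^d]$ of $\P^k$, the field $K(\Per_n)$ is generated by a root of unity of order $d^n-1$. So its degree over $K$ is less than $d^n$.

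Next, consider the birational map $(y_1,y_2)\mapsto(y_1^2y_2,y_1y_2)$ of $\P^2$, with exponent matrix $B=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and $d_1=(3+\sqrt5)/2$. It contracts the coordinate lines to coordinate points, so only the periodic points in the torus contribute to $K(\Per_n)$. We have $B^{2m}-I=c_mB^m(B-B^{-1})$ for an integer $c_m=O(d_1^m)$, and $(B-B^{-1})^2=5I$. Hence the points of period $2m$ in the torus are $5c_m$-torsion, and $[K(\Per_n):K]=O(d_1^{n/2})$ for even $n$.

Both bounds of Theorem \ref{t:sharp} are therefore optimal up to the factor $n$.
\end{example}

\end{document}
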